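\documentclass[12pt]{scrartcl}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\addtokomafont{section}{\rmfamily}
\addtokomafont{subsection}{\rmfamily}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}

\title{\rmfamily On the rate of convergence of minimizing maps into round spheres}
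\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We investigate how fast an energy minimizing map into a round sphere approaches its tangent map at an isolated singularity. For tangent maps given by harmonic quadratic polynomials we compare the reduced energy with the square of an algebraic obstruction, and we realize obstructions of every order by configurations of points and lines. It follows that Simon's logarithmic estimate cannot be improved for round spheres: the exact rate $|\log r|^{-1/2}$ occurs in every dimension $n\geq12$, and each rate $|\log r|^{-1/(2k-2)}$, $k\geq2$, occurs in suitable dimensions.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $B^n\subset\R^n$ be the unit ball and $M$ a closed real analytic Riemannian manifold. A map $u\in W^{1,2}(B^n,M)$ is \emph{energy minimizing} if it minimizes $\int|\nabla u|^2$ among the maps with its boundary values. At a singular point, say the origin, the rescalings $u(r\,\cdot)$ subconverge as $r\to0$ to a homogeneous \emph{tangent map} \cite{SU82}. Suppose that one tangent map is smooth away from the origin, so that it is the extension of a harmonic map $\phi:S^{n-1}\to M$. Simon \cite{Si83,Si96} proved that the tangent map is then unique and that
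\begin{equation}
\label{simon}
\|u(r\,\cdot)-\phi\|_{C^2(S^{n-1})}\leq C|\log r|^{-\tau}
\end{equation}
for small $r$ and some $\tau>0$ depending on $\phi$. A basic problem is to decide for which targets the logarithm can be replaced by a positive power of $r$.

The answer depends on the \emph{Jacobi fields} of $\phi$, that is, on the solutions of the linearized harmonic map equation. If all of them are \emph{integrable}, i.e.\ tangent to curves of harmonic maps, then a power rate holds \cite{AS}. The failure of integrability is measured by a function of finitely many variables, which we describe in the generality needed later.

Let $V$ be a Euclidean vector bundle with a metric connection over a closed Riemannian manifold $\Sigma$, and let $\cF(h)=\int_\Sigma F(x,h,\nabla h)$ for small sections $h$. Assume that $F$ is smooth, real analytic in its last two arguments (uniformly in $x$), and uniformly convex in the last one. Let $\cG$ be the $L^2$-gradient of $\cF$, assume $\cF(0)=0$ and $\cG(0)=0$, and put $K=\ker d\cG_0$. For small $\xi\in K$ there is a unique small section $h_\xi$ whose $L^2$-projection to $K$ is $\xi$ and which satisfies $\cG(h_\xi)\in K$. The analytic function $f(\xi)=\cF(h_\xi)$ is the \emph{reduced functional}. Adams and Simon \cite{AS} obtained the following result; see also \cite[\S1.1, \S2.2]{CT} for this formulation.

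\begin{prop}
\label{AS}
Suppose that the first nonzero term $f_p$ in the Taylor series of $f$, of degree $p\geq3$, is positive somewhere. Let $\nu>0$, and let $a(x,h,\dot h)$ and $b(x,h)$ be smooth endomorphisms of $V$ which vanish for $h=\dot h=0$. Then
\[\ddot h-\nu\dot h-\cG(h)=a\,\dot h+b\,\cG(h)\]
has a smooth solution on some half-cylinder $[T,\infty)\times\Sigma$ such that, as $t\to\infty$,
\[\|h(t)\|_{C^1}+\|\dot h(t)\|_{C^0}\to0\qquad\text{and}\qquad t^{1/(p-2)}h(t)\to w\ \text{ in }L^2\]
for some nonzero $w\in K$.
\end{prop}

The sign condition matters. Carducci and Tortone \cite{CT} recently showed that slowly converging solutions exist precisely when $f$ takes positive values arbitrarily close to the origin, and they found non-integrable minimal cones for which this fails. Moreover, a solution provided by Proposition~\ref{AS} need not be a minimizer.

Harmonic maps with logarithmic convergence were first constructed by Gulliver--White \cite{GW} and Adams--Simon \cite{AS}. If the target metric may be designed freely there is a great deal of flexibility: for smooth targets even the uniqueness of the tangent map of a minimizer fails, by work of White \cite{Wh} and Hirsch \cite{Hi}. Much less is known for the standard targets. All Jacobi fields are integrable for harmonic maps from $S^2$ to $S^2$ \cite{GW} and to $\C P^2$ \cite{LW02}. Pursuing a question of Simon, Lemaire and Wood \cite{LW09} found non-integrable Jacobi fields along harmonic maps from $S^2$ to $S^3$ and $S^4$. These are never tangent maps of minimizers, since minimizing maps from $B^3$ to $S^N$ are smooth for $N\geq3$ \cite{SU84}. To our knowledge it has remained open whether an energy minimizing map into a round sphere can converge more slowly than every power of $r$.

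In this article we show that it can, and that no exponent $\tau$ in \eqref{simon} works for all spheres. We say that $u:B^n\to S^N$ has \emph{logarithmic rate $\tau$} if it is smooth away from the origin, has a smooth nonconstant tangent map $\phi:S^{n-1}\to S^N$ there, and
\[|\log r|^{\tau}\big(u(r\,\cdot)-\phi\big)\]
converges in $L^2(S^{n-1})$ to a nonzero limit as $r\to0$. Balls carry the Euclidean metric and spheres the round one.

\begin{thm}
\label{main}
\begin{enumerate}[\upshape(i)]
\item For every $n\geq12$ there are $N$ and an energy minimizing map $B^n\to S^N$ with logarithmic rate $\frac12$. For $n=12$ one may take $N=9$.
\item Let $k\geq2$ be an integer, and let $n\geq48+88\log_2k$ be divisible by $4$. Then there are $N$ and an energy minimizing map $B^n\to S^N$ with logarithmic rate $\frac1{2k-2}$. Its tangent map takes values in no proper great subsphere.
\item Let $Z\subset\C^s$ be the zero set of finitely many integer polynomials vanishing at $0$. Then there are a harmonic map $\phi:S^{n-1}\to S^N$ and orthogonal actions of a finite cyclic group making $\phi$ equivariant, such that the germ at $\phi$ of the set of equivariant harmonic maps is real analytically isomorphic to the germ of $Z\times\R^d$ at $0$, for some $d$. All maps in this germ are energy minimizing tangent maps.
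\end{enumerate}
\end{thm}

In particular the best exponent in \eqref{simon} can be exponentially small in the dimension $n$.

Our tangent maps are quadratic eigenmaps. The algebraic description of such maps goes back to do Carmo and Wallach \cite{dCW}; see Toth's book \cite{To}. The main observation is that the reduced energy of an eigenmap of this kind, among even maps, is comparable to the \emph{square} of an algebraic obstruction. This settles the sign in Proposition~\ref{AS} at every order, without computing any Taylor coefficient. Minimality comes from Hardy's inequality, by an argument familiar from the equator map \cite{JK,Ho}. The encoding of polynomials by incidences is von Staudt's classical construction, which also underlies the universality theorems of Mn\"ev \cite{Mn} and Vakil \cite{Va}.

The article is organized as follows. In \S\ref{sec:eigen} we fix notation and define the algebraic obstruction. The second variation and the Jacobi fields are discussed in \S\ref{sec:second}, and the comparison with the reduced energy is proved in \S\ref{sec:reduced}. In \S\ref{sec:slow} we pass from an obstruction of finite order to a slowly converging minimizer. We attach eigenmaps to configurations of points and lines in \S\ref{sec:config}. Finally, \S\ref{sec:order} computes the order of the obstruction in our examples and completes the proof of Theorem~\ref{main}.

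Two questions are left untouched. Our proof of minimality needs $n\geq12$, and we do not know whether logarithmic rates occur for minimizers into spheres in lower dimensions. Nor do we know whether the rates can accumulate at $0$ when $n$ is fixed.

\section{The structure of quadratic eigenmaps}
\label{sec:eigen}

Let $n\geq5$. Integrals over $S^{n-1}$ are taken with respect to the invariant probability measure, and $\Delta$ denotes the nonnegative Laplacian of $S^{n-1}$. We identify homogeneous polynomials with their restrictions to the sphere.

A \emph{quadratic eigenmap} is a map $\phi:\R^n\to\R^{N+1}$ whose components are harmonic quadratic forms and which satisfies $|\phi(x)|^2=|x|^4$. On the sphere we have
\[\Delta\phi=2n\,\phi,\qquad|\nabla\phi|^2=2n,\]
so $\phi:S^{n-1}\to S^N$ is harmonic.

We fix a finite group $\Gamma\subset\mathrm{O}(n)$ which acts freely on $S^{n-1}$ and contains $-I$, together with an orthogonal representation of $\Gamma$ on $\R^{N+1}$ in which $-I$ acts trivially. We assume that $\phi$ is equivariant. The choice $\Gamma=\{\pm I\}$ is always possible. \emph{All maps on $S^{n-1}$ and all vector fields along $\phi$ are from now on assumed to be equivariant}; in particular they are even.

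Expansion in spherical harmonics gives a decomposition
\[H^1(S^{n-1},\R^{N+1})^\Gamma=\cC\oplus\cH\oplus\cR\]
into the parts of degree $0$, of degree $2$, and of degree at least $4$. The eigenmaps are the zeros of the quadratic map
\[\Theta:\cH\longrightarrow\{\text{quartic forms on }\R^n\},\qquad\Theta(q)=|q|^2-|x|^4 .\]
We put
\[K=\ker d\Theta_\phi=\{\xi\in\cH\mid\langle\phi,\xi\rangle\equiv0\}.\]
Corollary~\ref{jacobi} will show that this agrees with the notation of \S\ref{sec:intro}. Let $\Pi_\cH$ and $\Pi_K$ be the $L^2$-orthogonal projections, and note that $\Pi_K$ annihilates every function multiple of $\phi$.

Choose a linear projection $\mathrm{pr}$ onto the image of $d\Theta_\phi$. By the inverse function theorem,
\begin{equation}
\label{algchart}
q\longmapsto\big(\Pi_Kq,\ \mathrm{pr}\,\Theta(q)\big)
\end{equation}
is an analytic diffeomorphism from a neighbourhood of $\phi$ in $\cH$ to a neighbourhood of $0$ in $K\times\operatorname{im}d\Theta_\phi$. Let $q_\xi=\phi+\xi+O(|\xi|^2)$ be the preimage of $(\xi,0)$.

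\begin{defn}
The \emph{obstruction} of $\phi$ is the analytic map $\kappa(\xi)=\Theta(q_\xi)$, defined for small $\xi\in K$. Its order of vanishing at $0$, an element of $\{2,3,\ldots,\infty\}$, is the \emph{obstruction order} of $\phi$ with respect to $\Gamma$.
\end{defn}

\begin{lem}
\label{best}
For all $q\in\cH$ near $\phi$ we have $|\kappa(\Pi_Kq)|\leq C|\Theta(q)|$.
\end{lem}
\begin{proof}
Put $\xi=\Pi_Kq$. The inverse of \eqref{algchart} is Lipschitz, so $|q-q_\xi|\leq C|\Theta(q)|$. As $\Theta$ is locally Lipschitz too, the claim follows.
\end{proof}

\section{The second variation}
\label{sec:second}

Consider the symmetric bilinear form
\[Q(v,w)=\int\langle\nabla v,\nabla w\rangle-2n\langle v,w\rangle\]
on $\cC\oplus\cH\oplus\cR$. The three summands are $Q$-orthogonal. The form is negative definite on $\cC$, has $\cH$ as its radical, and is coercive on $\cR$. For a map $v$ into $S^N$ we have
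\[Q(v,v)=\int|\nabla v|^2-\int|\nabla\phi|^2 .\]
The restriction of $Q$ to \emph{tangent fields}, i.e.\ to maps $h$ with $\langle h,\phi\rangle\equiv0$, is the second variation of the energy at $\phi$.

The point of this section is that the tangent fields already carry the full index of $Q$. For $e\in\cC$ we use the standard test field $e^\top=e-\langle e,\phi\rangle\phi$, cf.\ \cite{SU84}.

\begin{lem}
\label{negative}
For all $e\in\cC$ we have $Q(e^\top,e^\top)\leq-2n\,\frac{n-4}{n+2}\,|e|^2$.
\end{lem}
\begin{proof}
Put $\phi_e=\langle e,\phi\rangle$. Then
\[|\nabla e^\top|^2=|\nabla\phi_e|^2+2n\phi_e^2,\qquad|e^\top|^2=|e|^2-\phi_e^2,\qquad\int|\nabla\phi_e|^2=2n\int\phi_e^2,\]
so that $Q(e^\top,e^\top)=2n\big(3\int\phi_e^2-|e|^2\big)$. Write $\phi_e(x)=\langle Ax,x\rangle$ with $A$ symmetric and traceless. Since $|\phi_e|\leq|e|$ on the sphere, the eigenvalues of $A$ have modulus at most $|e|$. Hence
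\[\int\phi_e^2=\frac{2\tr A^2}{n(n+2)}\leq\frac{2}{n+2}|e|^2 .\qedhere\]
\end{proof}

\begin{lem}
\label{coercive}
For $b\in\cC\oplus\cR$ let $\sigma(b)=\max\{|Q(b,e^\top)|\mid e\in\cC,\ |e|\leq1\}$. There are constants $c,C>0$ such that
\[Q(b,b)\geq c\|b\|_{H^1}^2-C\sigma(b)^2 .\]
\end{lem}
\begin{proof}
On $\cC\oplus\cR$ the form $Q$ is represented by an invertible self-adjoint operator and has index $\dim\cC$. Let $\cN=\{e^\top-\Pi_\cH e^\top\mid e\in\cC\}$. By Lemma~\ref{negative}, this is a negative definite subspace of dimension $\dim\cC$. Thus $\cC\oplus\cR=\cN\oplus\cN'$, where $\cN'$ is the $Q$-orthogonal complement, and $Q$ is nonnegative on $\cN'$. The restriction of $Q$ to $\cN'$ is still represented by an invertible operator, so it is coercive.

Write $b=b_0+b'$ accordingly. Since $\cN$ is finite-dimensional and nondegenerate, $\|b_0\|_{H^1}\leq C\sigma(b)$. The assertion follows from $Q(b,b)=Q(b_0,b_0)+Q(b',b')$.
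\end{proof}

\begin{cor}
\label{jacobi}
The space of equivariant Jacobi fields along $\phi$ is $K$.
\end{cor}
\begin{proof}
A tangent field $\xi$ is a Jacobi field if and only if $Q(\xi,h)=0$ for all tangent fields $h$. This holds for $\xi\in K$. Conversely, let $\xi$ be a Jacobi field and $b=\xi-\Pi_\cH\xi$. Then $Q(b,b)=Q(\xi,\xi)=0$ and $\sigma(b)=0$, so $b=0$ by Lemma~\ref{coercive}.
\end{proof}

\section{The reduced energy}
\label{sec:reduced}

We parametrize the maps into $S^N$ near $\phi$ by small tangent fields $h$, using
\[\pi(h)=\sqrt{1-|h|^2}\,\phi+h .\]
The normalized energy and its $L^2$-gradient are
\[\cF(h)=\tfrac12Q(\pi(h),\pi(h)),\qquad\cG(h)=d\pi_h^*(\Delta-2n)\pi(h),\]
where $d\pi_h^*$ is the pointwise adjoint of $d\pi_h$. The linearization $d\cG_0$ is the Jacobi operator, which is elliptic and self-adjoint with kernel $K$. Consequently
\begin{equation}
\label{anchart}
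h\longmapsto\big(\Pi_Kh,\ (1-\Pi_K)\cG(h)\big)
\end{equation}
is an analytic diffeomorphism between a neighbourhood of $0$ in the tangent fields of class $C^{2,1/2}$ and a neighbourhood of $0$ in $K\times(C^{0,1/2}\cap K^\perp)$. The preimage of $(\xi,0)$ is the field $h_\xi$ of \S\ref{sec:intro}, and $f(\xi)=\cF(h_\xi)$ is the reduced energy. We write $v_\xi=\pi(h_\xi)$.

\begin{lem}
\label{distance}
For small $\xi\in K$ we have $f(\xi)\geq c\|v_\xi-\Pi_\cH v_\xi\|_{H^1}^2$.
\end{lem}
\begin{proof}
Put $h=h_\xi$ and $b=v_\xi-\Pi_\cH v_\xi$. As $\cH$ is the radical of $Q$, every tangent field $\eta$ satisfies
\[(\cG(h),\eta)_{L^2}=Q(v_\xi,d\pi_h\eta)=Q(b,d\pi_h\eta).\]
Since $d\pi_h\eta-\eta=-(1-|h|^2)^{-1/2}\langle h,\eta\rangle\phi$, this gives
\begin{equation}
\label{almost}
\big|(\cG(h),\eta)_{L^2}-Q(b,\eta)\big|\leq C\|h\|_{C^1}\|b\|_{H^1}\|\eta\|_{H^1}.
\end{equation}
First take $\eta=\cG(h)$, which lies in the finite-dimensional space $K\subset\cH$. Then $Q(b,\eta)=0$, and we obtain $\|\cG(h)\|_{L^2}\leq C\|h\|_{C^1}\|b\|_{H^1}$. Next take $\eta=e^\top$ in \eqref{almost} to find
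\[\sigma(b)\leq C\|h\|_{C^1}\|b\|_{H^1}.\]
Finally $2f(\xi)=Q(b,b)$, so the claim follows from Lemma~\ref{coercive} once $\|h\|_{C^1}$ is small.
\end{proof}

\begin{thm}
\label{square}
There are constants $c,C>0$ such that, for all small $\xi\in K$,
\[c\,|\kappa(\xi)|^2\leq f(\xi)\leq C\,|\kappa(\xi)|^2 .\]
\end{thm}
\begin{proof}
For the lower bound put $q=\Pi_\cH v_\xi$ and $b=v_\xi-q$. Then $\Pi_Kq=\Pi_Kv_\xi=\Pi_Kh_\xi=\xi$. On the sphere we have
\[\Theta(q)=|q|^2-|v_\xi|^2=-\langle b,q+v_\xi\rangle .\]
Lemma~\ref{best} yields $|\kappa(\xi)|\leq C|\Theta(q)|\leq C\|b\|_{L^2}$, and Lemma~\ref{distance} applies.

For the upper bound consider $\tilde v=q_\xi/|q_\xi|$. Since $|q_\xi|^2=1+\kappa(\xi)$ on the sphere,
\[\|\tilde v-q_\xi\|_{C^3}\leq C|\kappa(\xi)|.\]
Write $\tilde v=\pi(\tilde h)$. Then $\Pi_K\tilde h=\Pi_K\tilde v=\xi+O(|\kappa(\xi)|)$, and
\[\cG(\tilde h)=d\pi_{\tilde h}^*(\Delta-2n)(\tilde v-q_\xi)\]
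is $O(|\kappa(\xi)|)$ in $C^{0,1/2}$. The inverse of \eqref{anchart} is Lipschitz, so $\|\tilde h-h_\xi\|_{C^{2,1/2}}\leq C|\kappa(\xi)|$. Therefore $\|v_\xi-q_\xi\|_{H^1}\leq C|\kappa(\xi)|$, and
\[2f(\xi)=Q(v_\xi-q_\xi,v_\xi-q_\xi)\leq C|\kappa(\xi)|^2 .\qedhere\]
\end{proof}

\begin{cor}
\label{leading}
If the obstruction order $k$ is finite, then the Taylor series of $f$ begins in degree $2k$, and $f_{2k}$ is positive somewhere.
\end{cor}
\begin{proof}
Let $\kappa_k\neq0$ be the leading term of $\kappa$. By Theorem~\ref{square}, $f(\xi)=O(|\xi|^{2k})$ and $f_{2k}\geq c|\kappa_k|^2$.
\end{proof}

\begin{cor}
\label{moduli}
Every equivariant harmonic map sufficiently close to $\phi$ in $C^{2,1/2}$ is a quadratic eigenmap.
\end{cor}
\begin{proof}
Such a map equals $v_\xi$ for a small critical point $\xi$ of $f$. By \L{}ojasiewicz's gradient inequality $|f|^{1-\theta}\leq C|\nabla f|$, valid near $0$ for some $\theta\in(0,1)$ because $f$ is analytic (see \cite{Si96}), we have $f(\xi)=0$. Lemma~\ref{distance} now gives $v_\xi\in\cH$.
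\end{proof}

\section{Slowly converging minimizers}
\label{sec:slow}

We first record the criterion for minimality. The competitors in it are arbitrary and need not be equivariant.

\begin{lem}
\label{hardy}
Let $u:\overline{B^n}\setminus\{0\}\to S^N$ be a smooth harmonic map with
\[\sup|x|^2|\nabla u|^2<\frac{(n-2)^2}{4}.\]
Then $u$ is the unique energy minimizing map with its boundary values.
\end{lem}
\begin{proof}
As $n\geq3$, we have $u\in W^{1,2}$, and cutting off near the origin shows that
\[\int_{B^n}\langle\nabla u,\nabla w\rangle=\int_{B^n}|\nabla u|^2\langle u,w\rangle\]
for all bounded $w\in W_0^{1,2}$. Let $v=u+w$ be a map into $S^N$ with the same boundary values as $u$. Then $2\langle u,w\rangle=-|w|^2$, and hence
\[\int_{B^n}|\nabla v|^2-\int_{B^n}|\nabla u|^2=\int_{B^n}|\nabla w|^2-|\nabla u|^2|w|^2 .\]
By Hardy's inequality $\int|\nabla w|^2\geq\frac{(n-2)^2}{4}\int|x|^{-2}|w|^2$, the right hand side is positive unless $w=0$.
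\end{proof}

The inequality $2n<\frac{(n-2)^2}{4}$ holds for all $n\geq12$. In these dimensions the homogeneous extension of any quadratic eigenmap is therefore energy minimizing.

\begin{thm}
\label{slow}
Let $n\geq12$, and let $\phi:S^{n-1}\to S^N$ be a quadratic eigenmap with finite obstruction order $k$ with respect to some $\Gamma$ as in \S\ref{sec:eigen}. Then there is an energy minimizing map $B^n\to S^N$ with tangent map $\phi$ and logarithmic rate $\frac1{2k-2}$.
\end{thm}
\begin{proof}
Since $\Gamma$ acts freely, equivariant tangent fields are the sections of the bundle $V=\phi^*TS^N/\Gamma$ over the closed manifold $\Sigma=S^{n-1}/\Gamma$. The integrand $\frac12|\nabla\pi(h)|^2-n$ of $\cF$ is analytic in $(h,\nabla h)$ and uniformly convex in $\nabla h$ for small $h$.

Put $u(e^{-t}\omega)=v(t,\omega)$ with $v=\pi(h)$. The map $u$ is harmonic if and only if $\ddot v-(n-2)\dot v-\Delta v$ is normal to $S^N$. Applying $d\pi_h^*$ and setting $A=d\pi_h^*d\pi_h$, this condition becomes
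\[\ddot h-(n-2)\dot h-\cG(h)=-A^{-1}d\pi_h^*\,d^2\pi_h(\dot h,\dot h)+(A^{-1}-1)\cG(h).\]
Since $A=1$ at $h=0$, this is an equation of the type in Proposition~\ref{AS}, with $\nu=n-2$. By Corollary~\ref{leading} the positivity hypothesis holds with $p=2k$. We obtain a solution $h$ on some $[T,\infty)\times\Sigma$ with
\[\|h(t)\|_{C^1}+\|\dot h(t)\|_{C^0}\to0,\qquad t^{1/(2k-2)}h(t)\to w\neq0\ \text{ in }L^2 .\]
As $v-\phi=h+O(|h|^2)$, also $t^{1/(2k-2)}(v(t)-\phi)\to w$ in $L^2$. Moreover
\[|x|^2|\nabla u|^2=|\dot v|^2+|\nabla v|^2\longrightarrow2n\]
uniformly as $x\to0$. For small $\rho>0$ the map $u(\rho\,\cdot)$ is thus energy minimizing on $B^n$ by Lemma~\ref{hardy}. The rescaling only translates $t$, so it does not affect the limit $w$.
\end{proof}

\section{Eigenmaps from configurations}
\label{sec:config}

In order to find obstructions of high order we use the group $\Gamma$ to control the space $\cH$. We first reduce the equation $\Theta=0$ to orthogonality relations between vectors in $\C^3$, and then express arbitrary polynomial equations by such relations.

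\subsection{The eigenmap of a graph}
\label{sec:graph}

Let $G$ be a simple graph on the vertex set $\{1,\ldots,\ell\}$. An \emph{orthogonal representation} of $G$ is a family $\alpha^0$ of unit vectors $\alpha^0_1,\ldots,\alpha^0_\ell$ spanning $\C^3$ such that $\langle\alpha_i^0,\alpha_j^0\rangle=0$ for every edge $ij$. The Hermitian product is taken to be linear in the first argument.

Let $n=4\ell$, and identify $\R^n$ with $\C^{2\ell}$, with coordinates $X_1,Y_1,\ldots,X_\ell,Y_\ell$. Put $d_i=10^i$ and assign to $X_i$ the weight $1+d_i$ and to $Y_i$ the weight $1-d_i$. Conjugate variables receive the opposite weights. Let $\Gamma$ be the group of $L$-th roots of unity acting with these weights, where $L>4(1+d_\ell)$ is a power of $2$. The weights are odd, so the action on $S^{n-1}$ is free and contains $-I$.

Two quadratic monomials have the same character of $\Gamma$ only if they have the same weight. Furthermore, the weight $n_0+\sum n_id_i$ of such a monomial determines the integers $n_0,\ldots,n_\ell\in[-2,2]$. Let $\mathcal M$ be the set of holomorphic quadratic monomials other than $X_1Y_1,\ldots,X_\ell Y_\ell$. We define the target representation as the sum of the following spaces, and list for each of them \emph{all} quadratic monomials of its weight.
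\[
\begin{array}{llll}
\text{summand}&\text{one for each}&\text{weight}&\text{monomials}\\ \hline
\C^3&&2&X_1Y_1,\ldots,X_\ell Y_\ell\\
\C&\text{vertex }i&2d_i&X_i\bar Y_i\\
\C&\text{non-edge }ij,\ i<j&d_i-d_j&X_i\bar X_j,\ Y_j\bar Y_i\\
\C&\mu\in\mathcal M&\text{that of }\mu&\mu
\end{array}
\]
These weights are even, so $-I$ acts trivially. They are also nonzero and pairwise distinct, even up to sign. All listed monomials are harmonic. Hence the elements of $\cH$ are exactly the maps
\[q=\Big(\sum_i\alpha_iX_iY_i,\quad\big(\beta_iX_i\bar Y_i\big)_i,\quad\big(\beta_{ij}X_i\bar X_j+\gamma_{ij}Y_j\bar Y_i\big)_{ij},\quad\big(\delta_\mu\mu\big)_\mu\Big)\]
with $\alpha_i\in\C^3$ and $\beta_i,\beta_{ij},\gamma_{ij},\delta_\mu\in\C$.

We now expand $\Theta(q)=|q|^2-|x|^4$. Up to conjugation, the only monomials that occur are $|X_iY_i|^2$, $|\mu|^2$, and $X_iY_i\bar X_j\bar Y_j$ with $i<j$. Their coefficients are
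\begin{align}
&|\alpha_i|^2+|\beta_i|^2-2&&\text{for each vertex }i,\label{eqa}\\
&|\delta_\mu|^2+\varepsilon_\mu-c_\mu&&\text{for each }\mu\in\mathcal M,\label{eqb}\\
&\langle\alpha_i,\alpha_j\rangle+\beta_{ij}\bar\gamma_{ij}&&\text{for each non-edge }ij,\label{eqc}\\
&\langle\alpha_i,\alpha_j\rangle&&\text{for each edge }ij.\label{eqd}
\end{align}
Here $c_\mu=1$ if $\mu$ is a square and $c_\mu=2$ otherwise. For a non-edge $ij$ we have $\varepsilon_{X_iX_j}=|\beta_{ij}|^2$ and $\varepsilon_{Y_iY_j}=|\gamma_{ij}|^2$, and in all other cases $\varepsilon_\mu=0$.

\begin{lem}
\label{graph}
Every orthogonal representation $\alpha^0$ of $G$ extends to a quadratic eigenmap $\phi\in\cH$ with the following properties.
\begin{enumerate}[\upshape(i)]
\item The Jacobian of \eqref{eqa}--\eqref{eqc} with respect to the variables $\Re\beta_i$, $\Re\delta_\mu$, $\gamma_{ij}$ is invertible at $\phi$.
\item The image of $\phi$ lies in no proper real subspace of the target.
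\end{enumerate}
\end{lem}
\begin{proof}
Take $\alpha=\alpha^0$, $\beta_i=\beta_{ij}=1$ and $\bar\gamma_{ij}=-\langle\alpha_i^0,\alpha_j^0\rangle$. Since $|\gamma_{ij}|\leq1$, we have $\varepsilon_\mu<c_\mu$ for all $\mu$, and we take $\delta_\mu=\sqrt{c_\mu-\varepsilon_\mu}>0$. Then \eqref{eqa}--\eqref{eqd} vanish.

The Jacobian in (i) is block triangular. Its diagonal blocks are multiplication by $2$, multiplication by $2\delta_\mu$, and complex conjugation, so it is invertible.

Suppose that a real linear form annihilates the image of $\phi$. The weights of the summands are nonzero and distinct up to sign, so we may separate them. It follows that on each summand the complex linear form with the given real part annihilates the corresponding component of $\phi$. The $\alpha_i^0$ span $\C^3$ and the other components are nonzero, so all these forms vanish. This proves (ii).
\end{proof}

\subsection{Points and lines}

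\begin{lem}
\label{staudt}
Let $P_1,\ldots,P_m\in\Z[z_1,\ldots,z_s]$ be nonzero polynomials vanishing at $0$. There is a graph $G$ with an orthogonal representation $\alpha^0$ and with $m$ distinguished edges such that the following holds.
\begin{enumerate}[\upshape(i)]
\item The functions \eqref{eqd} of the other edges have jointly surjective differential at $\alpha^0$. Let $\mathcal A\subset(\C^3)^\ell$ be the germ of the real analytic manifold on which they vanish.
\item There is a real analytic submersion $z:\mathcal A\to\C^s$ with $z(\alpha^0)=0$ such that, on $\mathcal A$, the function \eqref{eqd} of the $j$-th distinguished edge is $P_j(z)$ times a nowhere vanishing analytic function.
\end{enumerate}
For the single polynomial $z^k$, any number $\ell\geq12+22\log_2k$ of vertices can be attained.
\end{lem}
\begin{proof}
Each vertex will be called a point or a line. A point vertex represents the point $[\alpha_i]\in\C P^2$, and a line vertex represents the line $\alpha_i^\perp$. Edges run between points and lines, so that the vanishing of \eqref{eqd} means incidence.

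We add the vertices one at a time. A new vertex is either free, or a point on an earlier line, or the join of two earlier points in distinct positions, or the meet of two earlier lines in distinct positions. We connect it to the zero, one or two vertices used in its definition. The vectors of these earlier vertices are linearly independent at $\alpha^0$, so the new equations have surjective differential with respect to the new vector. By induction (i) holds for all edges created in this way. Different vertices are allowed to occupy the same position.

Begin with four free points $O,U,W,E$, placed in $\alpha^0$ at
\[[0:0:1],\qquad[1:0:0],\qquad[0:1:0],\qquad[1:1:1].\]
For nearby positions there is a unique projective transformation, depending analytically on them, which returns the four points to these places. We use it to define affine coordinates $(x,y)=[x:y:1]$. Thus a join with $U$ is a horizontal line and a join with $W$ is a vertical line. Add the lines
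\[OW=\{x=0\},\qquad EW=\{x=1\},\qquad OE=\{x=y\},\qquad EU=\{y=1\},\]
the line at infinity $UW$, and the point $(0,1)=EU\cap OW$. Then add $s$ points on $OW$, placed at the origin in $\alpha^0$, and denote their coordinates by $(0,z_1),\ldots,(0,z_s)$. All further vertices will be joins or meets. The $z_i$ can therefore be varied freely, and $z$ is a submersion.

From vertices at $(0,a)$, $(0,b)$ and $(0,c)$ we obtain a vertex at $(0,ab+c)$ in eleven steps.
\begin{itemize}
\item The horizontal line through $(0,a)$ meets $EW$ in $(1,a)$. The join of this point with $O$ meets $UW$ in $[1:a:0]$, whose join with $(0,c)$ is $\{y=ax+c\}$.
\item The horizontal line through $(0,b)$ meets $OE$ in $(b,b)$, whose join with $W$ is $\{x=b\}$.
\item The two resulting lines meet in $(b,ab+c)$. The horizontal line through this point meets $OW$ in $(0,ab+c)$.
\end{itemize}
In each step the two points or lines involved are distinct for \emph{all} values of $a,b,c$. Starting from $0,1,z_1,\ldots,z_s$, we can thus construct $(0,P(z))$ for any polynomial $P$ with nonnegative integer coefficients.

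Write $P_j=P_j^+-P_j^-$ with such polynomials $P_j^\pm$. Construct the points $(0,P_j^\pm(z))$ and then, as a new vertex, the horizontal line through $(0,P_j^-(z))$. The $j$-th distinguished edge connects this line with the point $(0,P_j^+(z))$. Up to nonzero analytic factors, their pairing is that of the vector $(0,P_j^+,1)$ with the covector $(0,1,-P_j^-)$, which is $P_j(z)$. It vanishes at $\alpha^0$ because $P_j(0)=0$. Choosing unit vectors for $\alpha^0$ completes the proof of (i) and (ii).

Repeated squaring computes $z^k$ in at most $2\log_2k$ multiplications. We then need ten initial vertices, one for $z$, eleven for each multiplication, and one final line. Isolated vertices may be added at will.
\end{proof}

\begin{cor}
\label{model}
Let $\phi$ be the eigenmap attached by Lemma~\ref{graph} to the data of Lemma~\ref{staudt}. Write $\Theta=(\Theta',\Theta'')$, where $\Theta''$ collects the coefficients belonging to the distinguished edges. Then $d\Theta'_\phi$ is surjective. On the manifold germ $\cY=\{\Theta'=0\}$ there is an analytic submersion $z:\cY\to\C^s$ with $z(\phi)=0$ such that each $\Theta''_j|_\cY$ is $P_j(z)$ times a nowhere vanishing analytic function.
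\end{cor}
\begin{proof}
By Lemma~\ref{graph} (i), the equations \eqref{eqa}--\eqref{eqc} determine $\Re\beta_i$, $\Re\delta_\mu$ and $\gamma_{ij}$ as analytic functions of the other coordinates. The remaining equations involve only $\alpha$. Hence $d\Theta'_\phi$ is surjective, $\cY$ is the product of $\mathcal A$ with a Euclidean space, and Lemma~\ref{staudt} (ii) applies.
\end{proof}

\section{The order of the obstruction}
\label{sec:order}

It remains to determine the obstruction order for two families of eigenmaps.

\subsection{Obstructions of second order}

A \emph{base point} of a quadratic eigenmap $\psi$ is a nonzero vector $\zeta\in\C^n$ at which the complex polynomial extension of $\psi$ vanishes. From $|\psi|^2=|x|^4$ we see that a base point satisfies $\sum\zeta_i^2=0$.

\begin{lem}
\label{base}
If $\psi:S^{n-1}\to S^{N-1}$ has a base point, then $\phi=(\psi,0):S^{n-1}\to S^N$ has obstruction order $2$ with respect to $\Gamma=\{\pm I\}$.
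\end{lem}
\begin{proof}
Let $\zeta$ be a base point, and choose $i$ with $\zeta_i\neq0$. The harmonic form $g=x_i^2-\frac1n|x|^2$ satisfies $g(\zeta)=\zeta_i^2\neq0$, and $\xi=(0,g)$ belongs to $K$. Since $\phi(\zeta)=0$ and $q_{t\xi}=\phi+t\xi+O(t^2)$, evaluating the quartic form $\kappa(t\xi)$ at $\zeta$ gives
\[\kappa(t\xi)(\zeta)=t^2g(\zeta)^2+O(t^3).\qedhere\]
\end{proof}

\begin{lem}
\label{existence}
For every $n\geq12$ there is a quadratic eigenmap on $\R^n$ with a base point. For $n=12$ there is one with values in $S^8$.
\end{lem}
\begin{proof}
Let $x,y$ range over a six-dimensional subspace of the octonions. Then
\[\psi(x,y)=\big(|x|^2-|y|^2,\ 2xy\big)\in\R^9\]
is a quadratic eigenmap on $\R^{12}$. Any pair $(x,0)$ with $x$ a nonzero complex null vector is a base point.

If $\psi$ is a quadratic eigenmap on $\R^n$ with base point $\zeta$, then
\[(x,t)\longmapsto\Big(\sqrt{1-\tfrac1{n^2}}\;\psi(x),\ \ \sqrt{2+\tfrac2n}\;tx,\ \ \tfrac1n|x|^2-t^2\Big)\]
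has harmonic components and squared norm $(|x|^2+t^2)^2$. It is thus a quadratic eigenmap on $\R^{n+1}$, and $(\zeta,0)$ is a base point.
\end{proof}

\subsection{Obstructions of arbitrary order}

\begin{prop}
\label{orderk}
For $k\geq2$, the eigenmap of Corollary~\ref{model} associated with the single polynomial $z^k$ has obstruction order $k$ with respect to the cyclic group $\Gamma$ of \S\ref{sec:graph}.
\end{prop}
\begin{proof}
On $\cY$ the norm $|\Theta|$ is comparable to $|z|^k$. Since $k\geq2$, the differential $d\Theta_\phi$ vanishes on $T_\phi\cY=\ker d\Theta'_\phi$, and so $K=T_\phi\cY$. In particular $\Pi_K:\cY\to K$ is a local diffeomorphism. Applying Lemma~\ref{best} to the point of $\cY$ lying over $\xi$, we obtain
\[|\kappa(\xi)|\leq C|\xi|^k .\]

Conversely, $d\Theta'_\phi$ is surjective, so there is a point $q'\in\cY$ with
\[|q'-q_\xi|\leq C|\Theta'(q_\xi)|\leq C|\kappa(\xi)|.\]
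Then $|\Theta(q')|\leq C|\kappa(\xi)|$ and $q'=\phi+\xi+O(|\xi|^2)$. It follows that
\[\big|dz_\phi(\xi)+O(|\xi|^2)\big|^k=|z(q')|^k\leq C|\kappa(\xi)|.\]
As $dz_\phi$ does not vanish on $K$, the order of $\kappa$ is exactly $k$.
\end{proof}

\begin{rem}
For these maps the \L{}ojasiewicz--Simon inequality $|\cF|^{1-\theta}\leq C\|\cG\|_{L^2}$ can only hold with $\theta\leq\frac1{2k}$. Indeed, $\cG(h_\xi)=\nabla f(\xi)=O(|\xi|^{2k-1})$, while $f$ is of exact order $2k$ along a suitable ray by Corollary~\ref{leading}.
\end{rem}

We can now prove Theorem~\ref{main}. By Lemmas~\ref{base} and~\ref{existence}, for every $n\geq12$ there is a quadratic eigenmap of obstruction order $2$, with values in $S^9$ if $n=12$. Theorem~\ref{slow} turns it into a minimizer with logarithmic rate $\frac12$, which is (i).

For (ii), write $n=4\ell$, so that $\ell\geq12+22\log_2k$. Lemma~\ref{staudt} and Proposition~\ref{orderk} provide an eigenmap on $\R^n$ of obstruction order $k$. It lies in no proper great subsphere by Lemma~\ref{graph} (ii), and Theorem~\ref{slow} yields the required minimizer.

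For (iii), apply Corollary~\ref{model} to nonzero polynomials defining $Z$; here $n=4\ell\geq40$. By Corollary~\ref{moduli}, the equivariant harmonic maps near $\phi$ are the zeros of $\Theta$. These form the set $z^{-1}(Z)\subset\cY$, whose germ is isomorphic to that of $Z\times\R^d$ because $z$ is an analytic submersion. Their homogeneous extensions are energy minimizing by Lemma~\ref{hardy}. \qed

\end{document}
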